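# The Reliability Function of a Discrete Memoryless Channel Cannot Be Computed to Within Any Constant Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Below the critical rate, the reliability function of a discrete memoryless channel (DMC) is known in general only through upper and lower bounds. We prove that no algorithm can determine it even up to a constant factor. Given a Turing machine and any integer $\Gamma$, we construct a DMC with strictly positive rational transition probabilities, an interval of rates and a number $E_0$. If the machine halts, the stochastic likelihood decoder achieves the exponent $\Gamma E_0$ at these rates. If it does not, no code and no decoder achieve more than $E_0$. Consequently, every computable achievable exponent, and every effective family of converse bounds, is off by an arbitrarily large factor on some channel. The same inapproximability holds for the best minimum distance of codes of a given rate under a general additive distance.

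## 1. Introduction

The random coding and sphere-packing bounds determine the reliability function of a DMC above the critical rate [1], [2]. At lower rates, the classical tool is expurgation. Merhav [3] derived an expurgated bound for the generalized likelihood decoder, and asked whether it could help to close the gap between the known lower and upper bounds. Several results have narrowed that gap. Katsman, Tsfasman and Vladut [4], and Dalai and Polyanskiy [5], showed that even the multi-letter expurgated bound is not always tight, and improved converse bounds have also been found [6].

This work shows that the gap cannot be closed, and that the ratio between computable upper and lower bounds cannot even be kept bounded.

The closest earlier result is due to Boche and Deppe [7], who proved that the reliability function is not a Turing computable performance function. In their setting the channel is given by a program that approximates its entries, and the obstruction is the jump of zero-error quantities when an entry vanishes. That obstruction is absent for a positive matrix of rational numbers. Computability has also been questioned for the asymptotic bound of error-correcting codes [8] and for the Shannon capacity of graphs [9]. Uncomputability is known for a one-shot entanglement-assisted zero-error capacity [10].

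The contributions are the following.

1. We show that the reliability function of positive rational DMCs cannot be approximated within any constant factor.
2. We prove the same for the minimum distance problem with a general additive distance, as formulated in [11].
3. We establish a rigidity lemma, which forces certain symbols of a nearly optimal code to be literal copies of other symbols. The pattern of copying turns a code into a system of permutations.

The undecidable problem we start from concerns finite permutation actions. It is due to Bowen, Chapman, Lubotzky and Vidick [12], [13], who build on $\mathrm{MIP}^*=\mathrm{RE}$ [14].

Several ideas are borrowed. Placing one symbol in two positions that protect complementary pairs is the idea behind the diagonal code for a graph and its complement (see [15]). Lemma 3 uses the restriction argument of [16]. Lemma 4 is a form of reverse hypercontractivity [17]. Lemma 5 is a dictatorship test, which uses conditionally independent copies as in [18] and the robust Arrow theorem [19], [20].

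Section 2 gives notation and background, and Section 3 states the results. Section 4 contains the construction and the direct part, and Section 5 the converse. The lemmas are proved in the appendices.

## 2. Notation Conventions and Background

### 2.1 Notation Conventions

Logarithms are to base 2, except in Appendix C. The indicator of an event is $\mathcal I\{\cdot\}$. The restriction of a word $a$ to a set $T$ of positions is $a_T$. The *density* of $A\subseteq V^S$ is $|A|/|V|^{|S|}$.

A *distance* on a finite alphabet $\mathcal X$ is a symmetric function $d:\mathcal X^2\to\{0,1,2,\dots\}$ that vanishes on the diagonal. It is extended to words by summation.

The construction has a large parameter $q$, which is chosen after all the others. The block length $n$ then tends to infinity. We write $o(n)$ for a quantity bounded by $\xi(q)n$, where $\xi(q)\to0$ as $q\to\infty$. All thresholds on the parameters are computable from the proofs.

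### 2.2 Background: The Reliability Function

Let $P_e(n,R)$ be the least average error probability of a code with $\lceil2^{nR}\rceil$ messages and length $n$ over the DMC $W$. Define

$$\underline E(R,W)=\liminf_{n\to\infty}\frac{-\log P_e(n,R)}n,\qquad \overline E(R,W)=\limsup_{n\to\infty}\frac{-\log P_e(n,R)}n .$$

Our results apply to either definition of the reliability function. On receiving $\boldsymbol z$, the *likelihood decoder* selects the codeword $\boldsymbol x$ with probability proportional to $W(\boldsymbol z|\boldsymbol x)$.

### 2.3 Background: Local Constraints on Permutations

We use the following consequence of the main theorems of [12], [13] on subgroup tests.

**Theorem A.** *There is an algorithm that maps a Turing machine to a finitely generated free group $F$, a finite set $K\subset F$, a family $\mathcal P$ of subsets of $K$, and a rational $\gamma_0>0$, with the following property. Say that a point of a finite $F$-set passes if its stabilizer meets $K$ in a member of $\mathcal P$. If the machine halts, there is a nonempty finite $F$-set in which every point passes. Otherwise, in every nonempty finite $F$-set, at least a fraction $\gamma_0$ of the points fail.*

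A *triangle system* consists of finite sets of indices $\mathcal S$, of names and of labels. Each label $\ell$ specifies its own name $\nu(\ell)$, a name $\nu_s(\ell)$ for every $s\in\mathcal S$, and a set $\mathcal T(\ell)\subseteq\mathcal S^3$.

A *model* is a nonempty finite set with permutations $\sigma_s$, $s\in\mathcal S$, and a label $\ell_i$ at every point $i$. The point $i$ is *satisfied* if

$$\nu(\ell_{\sigma_s(i)})=\nu_s(\ell_i)\ \text{ for all } s,\qquad \sigma_u(i)=\sigma_s(\sigma_t(i))\ \text{ for all }(u,s,t)\in\mathcal T(\ell_i).$$

**Lemma 1.** *From a Turing machine one can compute a triangle system and a rational $\gamma\in(0,1)$ such that the following holds. If the machine halts, some model has all its points satisfied. Otherwise, every model has at least a fraction $\gamma$ of unsatisfied points.*

The proof is in Appendix A.

## 3. Main Results

**Theorem 1.** *There is an algorithm that, given a Turing machine and an integer $\Gamma\ge1$, outputs a DMC $W$ with positive rational entries and rationals $0<R_1<R_2$ and $E_0\ge1$, such that for all $R\in(R_1,R_2]$:*

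*(a) If the machine halts, then $\underline E(R,W)\ge\Gamma E_0$, and the likelihood decoder achieves this exponent.*

*(b) If it does not halt, then $\overline E(R,W)\le E_0$.*

Theorem 1 follows from a statement about codes alone.

**Theorem 2.** *There is an algorithm that, given a Turing machine and an integer $\Gamma\ge1$, outputs a finite alphabet $\mathcal X$, a distance $d$, and rationals $0<R_1<R_2$ and $\delta>0$, such that for all sufficiently large $n$:*

*(a) If the machine halts, some code in $\mathcal X^n$ has at least $2^{nR_2}$ words and minimum distance at least $\Gamma\delta n$.*

*(b) If it does not halt, every code with at least $2^{nR_1}$ words has two distinct words at distance at most $\delta n$.*

*Proof of Theorem 1.* Apply Theorem 2 with $2\Gamma$. Let $N=|\mathcal X|$ and $\bar d=\max d$, and let $b$ be a large integer. The channel outputs are the subsets of $\mathcal X$ with one or two elements. For input $x$, give the output $\{x,x'\}$ the weight $2^{-bd(x,x')}$, and give every output that does not contain $x$ the weight $2^{-2b\bar d}$. The row sums lie in $[1,N^2]$. Normalizing the rows gives a channel with

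$$\sum_z\sqrt{W(z|x)W(z|x')}\le N^22^{-bd(x,x')},\qquad W(\{x,x'\}|x)\ge N^{-2}2^{-bd(x,x')}. \tag{1}$$

Set $E_0=b\delta+2\lceil\log N\rceil$.

Suppose that the machine halts. The likelihood decoder selects $\boldsymbol x'$ in place of $\boldsymbol x$ with probability at most $\sqrt{W(\boldsymbol z|\boldsymbol x')/W(\boldsymbol z|\boldsymbol x)}$. By (1) and Theorem 2(a), its exponent is at least $2\Gamma b\delta-2\log N-R_2$. This is at least $\Gamma E_0$ for large $b$.

Suppose that it does not halt, and take any code and decoder of rate $R$ with error probability $P_e$. At least half of the messages have error probability at most $2P_e$. By Theorem 2(b), two of these have codewords $\boldsymbol x,\boldsymbol x'$ at distance at most $\delta n$. The output $(\{x_i,x_i'\})_{i\le n}$ has probability at least $2^{-nE_0}$ under both. Hence $4P_e\ge2^{-nE_0}$. $\square$

**Corollary.** *Fix $\Gamma\ge1$, and consider positive rational channels and rational rates.*

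*(i) If an algorithm computes a number $L(R,W)\le\overline E(R,W)$ for every input, then $\underline E>\Gamma L+\Gamma$ for some input.*

*(ii) If an algorithm enumerates upper bounds on $\underline E(R,W)$ for every input, then for some input all of them exceed $\Gamma\overline E+\Gamma$.*

*Proof.* Apply Theorem 1 with $3\Gamma$. If (i) failed, halting would give $L\ge2E_0$ and non-halting would give $L\le E_0$, which decides the halting problem. If (ii) failed, a bound at most $2\Gamma E_0$ would appear exactly when the machine does not halt. The non-halting machines would then be enumerable. $\square$

**Discussion.** The corollary covers all numerically evaluable single-letter bounds. Part (ii) also covers infinite hierarchies of converse bounds. Since the block length needed for a small error probability is inversely proportional to the exponent, its order of magnitude cannot be computed either. The channels have zero-error capacity zero, so their exponents are finite.

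The alphabets are very large and depend on the machine and on $\Gamma$. The theorems say nothing about any one small channel, such as the binary symmetric channel. They also leave open the computability of the Shannon capacity of graphs, which would require $\delta=0$ in Theorem 2(b).

## 4. The Construction and the Direct Part

### 4.1 A Colored Graph

We use a graph on $V=\{1,\dots,q\}$ whose edges are colored from a fixed finite set. Two vertices are *related* if they are adjacent or equal. Let $\tau=\log^2q$.

**Lemma 2.** *For all large $q$ there is such a graph with the following properties.*

- *(G1) Every vertex is related to at most $\tau\sqrt q$ vertices. At most $\tau$ vertices are related to both of two distinct vertices.*
- *(G2) If $|U|,|U'|\ge q^{3/4}$, then every color appears on at least $|U||U'|/(2\sqrt q)$ pairs of $U\times U'$.*
- *(G3) For any permutations $\pi,\pi'$ of $V$, at most $\tau q$ ordered edges $(v,v')$ have $\pi(v)\ne v$ and $\pi(v)$ related to $\pi'(v')$.*

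Such a graph can be found by exhaustive search. In the next three lemmas, $m$ is a fixed integer, $1\le|S|\le n$, and $q$ is large in terms of $m$ and $\varepsilon$.

**Lemma 3.** *Let $Y$ be a random word over $V$ of length at most $mn$. There is an event, determined by $Y$ and of probability at least $q^{-o(n)}$, with the following property. Two independent words drawn from the law of $Y$ given this event are adjacent in $o(n)$ coordinates on average.*

**Lemma 4.** *Let $A,A'\subseteq V^S$ have density at least $q^{-\varepsilon n}$, and prescribe a color $c_j$ for every $j\in S$. There are a set $E\subseteq S$ with $|E|\le17\varepsilon n$ and a set of at least $q^{3|S\setminus E|/2-5\varepsilon n}$ pairs $(a,a')\in A\times A'$ such that $(a_E,a'_E)$ is the same for all these pairs, and $(a_j,a_j')$ has color $c_j$ for every $j\notin E$.*

**Lemma 5 (rigidity).** *There is a computable $\varepsilon_*=\varepsilon_*(m)>0$ such that the following holds for $\varepsilon\le\varepsilon_*$. Let $\mathcal G$ be a set of at least $q^{3|S|/2-\varepsilon n}$ pairs $(a,a')\in V^S\times V^S$, each adjacent in every coordinate. Let $y_h,y'_h$, for $h\in Z$ with $|Z|\le mn$, be $V$-valued functions such that $y_h(a)$ is related to $y'_h(a')$ throughout $\mathcal G$.*

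*Then $\mathcal G$ has a subset of at least $q^{3|S|/2-\varepsilon^{1/10}n}$ pairs on which, for each $h$, one of the following holds: $y_h(a)$ is constant, $y_h'(a')$ is constant, or $y_h(a)=a_j$ for a fixed $j$.*

Lemmas 2–4 are proved in Appendix B, and Lemma 5 in Appendix C.

### 4.2 The Alphabet and the Distance

Take the triangle system of Lemma 1, put $m=|\mathcal S|$, and define

$$g=\frac\gamma{13m^2},\quad \beta=\frac g{10},\quad \Delta=\Big\lceil\frac mg\Big\rceil,\quad D=(2m+1)^3,\quad \eta=\frac\beta{10\Gamma D},\quad J=\Big\lceil\frac{m^3}\eta\Big\rceil .$$

Let $\varepsilon_0=\lambda$ and $\varepsilon_{k+1}=\varepsilon_k^{1/20}$. Choose $\lambda$, the reciprocal of an integer, so small that for all $k\le2m/\eta$,

$$11\varepsilon_k\le\varepsilon_*,\qquad 200\Delta\varepsilon_k\le\eta,\qquad (11\varepsilon_k)^{1/10}+35\varepsilon_k\le\varepsilon_{k+1}. \tag{2}$$

The *signals* are the symbols $[s,\nu]$, for $s\in\mathcal S$ and names $\nu$, and the symbols $[\rho,r,+]$ and $[\rho,r,-]$, for $\rho\in\mathcal S^3$ and $1\le r\le J$. The colors of our graph are the nonempty sets of signals. Put $c(v,v')=\emptyset$ if $v=v'$. Let $c(v,v')$ be the color of $(v,v')$ if this is an edge, and let $c(v,v')=\bot$ otherwise.

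Choose $q$ such that $q^\lambda$ is a power of two, and let $|\Sigma|=q^\lambda$. A letter of $\mathcal X$ is a tuple

$$x=(\ell,w,a,(y_s)_{s\in\mathcal S}),\qquad \ell\text{ a label},\quad w\in\Sigma,\quad a,y_s\in V .$$

Letters with different labels have distance zero. For two letters with the same label $\ell$, write $c=c(a,a')$ and $c_s=c(y_s,y_s')$. They raise an *alarm* if

- (A0) $c=\bot$, or $c$ contains some $[s,\nu]$ with $\nu\ne\nu(\ell)$.

They also raise an alarm if no $c_s$ equals $\bot$ and one of the following holds, for some $s$ or for some $\rho=(u,s,t)$ and $r$.

- (A1) $[s,\nu_s(\ell)]\in c_s$.
- (A2) Exactly one of $[\rho,r,+]\in c_u$ and $[\rho,r,-]\in c_t$ holds, or both hold and $\rho\notin\mathcal T(\ell)$.
- (A3) $[\rho,r,-]\in c$ and $[\rho,r,+]\in c_s$.

Their distance is

$$d(x,x')=\lambda^{-1}\,\mathcal I\{w=w',\,a\ne a'\}+\mathcal I\{w\ne w',\,a=a'\}+\mathcal I\{\text{alarm}\}. \tag{3}$$

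Thus a position where both $w$ and $a$ differ contributes only through alarms. Finally, set

$$\delta=5\eta,\qquad R_1=(1+\lambda-3\beta\lambda)\log q,\qquad R_2=(1+\lambda-2\beta\lambda)\log q-3 .$$

We have $R_1<R_2$ for large $q$.

### 4.3 Proof of Theorem 2(a)

Take a model with all points satisfied. Disjoint copies of it fill $n'=n-O(1)$ positions, and we keep the remaining positions constant. By the Gilbert bound there are:

- a code in $\Sigma^{n'}$ with Hamming distance at least $\beta n'$ and size at least $2^{-n'}q^{\lambda(1-\beta)n'}$;
- a code in $V^{n'}$ with Hamming distance at least $\beta\lambda n'$ and size at least $2^{-n'}q^{(1-\beta\lambda)n'}$.

For every $w$ in the first code and $a$ in the second, form the word whose $i$-th letter is $(\ell_i,w_i,a_i,(a_{\sigma_s(i)})_s)$. This gives at least $2^{nR_2}$ words.

Consider two of them, and suppose that $a_j\ne a_j'$. We claim that there is an alarm within distance 3 of $j$ in the graph that joins every $i$ to every $\sigma_s(i)$. We may assume that (A0) does not occur within that distance. Then $c(a_j,a_j')$ contains a signal, and no $c_s$ equals $\bot$ within distance 2 of $j$. There are three cases, with $\rho=(u,s,t)$ in the last two.

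- The signal is $[s,\nu(\ell_j)]$. Then (A1) holds at $\sigma_s^{-1}(j)$.
- The signal is $[\rho,r,+]$. Let $i=\sigma_u^{-1}(j)$. If (A2) fails at $i$, then $\rho\in\mathcal T(\ell_i)$ and $\sigma_t(i)$ carries $[\rho,r,-]$. Since $\sigma_s(\sigma_t(i))=j$, (A3) holds at $\sigma_t(i)$.
- The signal is $[\rho,r,-]$. Let $i=\sigma_t^{-1}(j)$. If (A2) fails at $i$, then $\sigma_u(i)=\sigma_s(j)$ carries $[\rho,r,+]$, and (A3) holds at $j$.

Hence the number of alarms is at least $|\{j:a_j\ne a_j'\}|/D$. If $w\ne w'$, the last two terms of (3) sum to at least $\beta n'/D$. If $w=w'$, the first term sums to at least $\beta n'$. For large $n$, both bounds are at least $\beta n/(2D)=\Gamma\delta n$. $\square$

## 5. The Converse Part

We prove Theorem 2(b). Suppose that the machine does not halt, and that a code of rate at least $R_1$ has all its distances greater than $5\eta n$. We will find which symbols of the code are copies of others. Wherever this pattern violates the triangle system, the symbols $a$ can differ without raising alarms, and this produces two close codewords.

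A *register* is a pair $h=(i,s)$, and $y_h$ is the symbol $y_s$ at position $i$.

### Step 1: A dense subcode

At a cost of a factor $q^{o(n)}$, assume that all codewords have the same labels $\ell_1,\dots,\ell_n$. Among codewords with the same $(w,a)$, only alarms contribute to the distance, and each alarm requires an adjacent register. Apply Lemma 3 to the registers of a uniformly chosen member of such a set. The resulting subset must be a single word, since otherwise two of its words would be at distance $o(n)$. So the set has at most $q^{o(n)}$ words.

Keeping one word from each set, we obtain

$$C\subseteq\Sigma^n\times V^n,\qquad |C|\ge q^{(1+\lambda-4\beta\lambda)n}, \tag{4}$$

and every $y_h$ is a function on $C$.

### Step 2: A decomposition into leaves

A *node* consists of:

- a word $w$ and an integer *level* $k$;
- a set $B$ of *dead* positions, whose complement $S$ is the set of *live* positions;
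- a set $A$ of words $a$ that agree on $B$ and satisfy $(w,a)\in C$, viewed as a subset of $V^S$;
- a set of *resolved* registers.

Each resolved register $h$ is either declared constant, and is constant on $A$, or has a designated *source* $j$, with $y_h=a_j$ on $A$. A position $i$ is *complete* if all its registers are resolved. If $i$ is complete and $(i,s)$ has source $j$, we draw an *$s$-arc* $i\to j$.

A *broken triangle* consists of a complete position $i$ and a triple $\rho=(u,s,t)\in\mathcal T(\ell_i)$, with a $u$-arc $i\to j_+$ and a $t$-arc $i\to j_-$, such that:

- $j_+$ and $j_-$ are live (they may coincide);
- no other $u$-arc enters $j_+$, and no other $t$-arc enters $j_-$;
- there is no $s$-arc $j_-\to j_+$.

Say that a position $j$ *lacks* $s$ if no $s$-arc $i\to j$ has $\nu_s(\ell_i)=\nu(\ell_j)$. A live position is *open* if it lacks some $s$ or is an end $j_\pm$ of a broken triangle. It is *crowded* if more than $\Delta$ arcs enter it.

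Let $C_B$ be the set of codewords that have the node's values $(w_B,a_B)$. A set $B_1$ of $\lceil\eta\lambda n\rceil$ live positions is *heavy* if at least a fraction $q^{-\lambda|B_1|/2}$ of $C_B$ has the node's value $w_{B_1}$.

The roots are the full fibers $\{a:(w,a)\in C\}$, with $k=0$, no dead positions and no resolved registers. We discard roots of density less than $q^{-4\beta\lambda n}/n$. To each node we apply the first applicable rule.

1. If there is a heavy set, declare one such set dead.
2. If some live position is crowded or not open, declare it dead. Repeat this, one position at a time, until all live positions are open and uncrowded.
3. Otherwise, repeatedly remove from $A$ a subset of density at least $q^{-\varepsilon_{k+1}n}$ on which at least $\eta n/2$ unresolved registers are constant or equal to fixed coordinates of $a$. Each removed subset is a child of level $k+1$, with these registers resolved. When no such subset remains, the remainder is a *leaf* of level $k$.

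After rule 1 or 2, we split $A$ into children according to the values of $a$ at the newly dead positions. These children, and the leaf in rule 3, are discarded if their density is less than $1/n$ times that of their parent. Children inherit all resolved registers and their sources.

Along a branch, rule 1 is used at most $1/(\eta\lambda)$ times, the level is at most $2m/\eta$, and rule 2 is never used twice in a row. So the depth is bounded independently of $n$ and $q$. The discarded nodes contain a fraction $O(1/n)$ of $C$. For large $n$, every leaf of level $k$ has density at least $q^{-2\varepsilon_kn}$.

### Step 3: Many positions remain live

We first bound the number of positions that die by rule 1. For $x\in C$, let $C(x,B)$ be the set of codewords that agree with $x$ in $(w,a)$ on $B$, and put

$$\varphi(B)=(1+\lambda)(n-|B|)-\log_q|C(x,B)|\ \ge0 .$$

By (4), $\varphi(\emptyset)\le4\beta\lambda n$. By a union bound, all but a fraction $2(3/8)^n$ of the codewords $x$ have the following two properties, for all disjoint $B,B_1$:

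- at least a fraction $8^{-n}q^{-\lambda|B_1|}$ of $C(x,B)$ agrees with $x$ in $w$ on $B_1$;
- of those, at least a fraction $8^{-n}q^{-|B_1|}$ also agrees with $x$ in $a$ on $B_1$.

Discard the leaves that contain no such $x$. At least half of $C$ remains.

Along the branch of such an $x$, rule 2 increases $\varphi$ by at most $o(n)$, and rule 1 decreases it by at least $\lambda|B_1|/2-o(n)$. Therefore at most $8\beta n+o(n)\le gn$ positions die by rule 1. There are at most $mn$ arcs, so at most $gn$ positions die by being crowded. Call the other dead positions *closed*.

**Claim.** *Every remaining leaf has more than $gn$ live positions.*

Suppose not. Then at least $(1-3g)n$ positions are closed. For each closed $j$ and each $s$, choose an $s$-arc $i\to j$ with $\nu_s(\ell_i)=\nu(\ell_j)$ that was present when $j$ died. Each position emits at most one $s$-arc. So the chosen $s$-arcs form a partial injection, and at most $3gn$ other $s$-arcs exist. Extend the injection to a permutation $\sigma_s$. With the labels $\ell_i$, this defines a model.

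Call $j$ *good* if it is closed and exactly one $s$-arc enters it for every $s$. At most $3g(m+1)n$ positions are not good. Hence all but $12m^2gn$ positions $i$ have the following properties: for all $s$ and $t$, the $s$-arcs leaving $i$ and $\sigma_t(i)$ exist and are chosen, and $\sigma_s(i)$ is good.

Such an $i$ is satisfied. The condition on names holds by the choice of arcs. Let $(u,s,t)\in\mathcal T(\ell_i)$, and put $j_+=\sigma_u(i)$ and $j_-=\sigma_t(i)$. Consider the moment at which the first of these two positions died. Its chosen arc from $i$ was present, so $i$ was complete, and both positions were still live. The dying position was not open, so this triangle was not broken. The only possible reason is an $s$-arc $j_-\to j_+$. Thus $\sigma_s(\sigma_t(i))=\sigma_u(i)$.

Since $12m^2g<\gamma$, this contradicts Lemma 1 and proves the claim.

### Step 4: Choosing two leaves

In a leaf, call a resolved register *fixed* if it is declared constant or has a dead source. Call it *moving* otherwise. The *profile* of a leaf records $B$, $k$, and which registers are unresolved, fixed and moving. There are $q^{o(n)}$ profiles.

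For each $B$, the sets $C_B$ partition $C$. So there are a profile and values $(w_B,a_B)$ such that the leaves with these data cover a fraction $q^{-o(n)}$ of $C_B$. Apply Lemma 3 to the fixed registers of a uniform codeword in these leaves. Then draw two independent codewords from the resulting subset, which is still a fraction $q^{-o(n)}$ of $C_B$.

No leaf has a heavy set. So the probability that the two words $w,w'$ agree in $\eta\lambda n$ or more live positions is at most $2^nq^{o(n)}q^{-\eta\lambda^2n/2}$, which tends to zero. We therefore obtain two leaves, with data $(w,A)$ and $(w',A')$, such that:

- they have the same profile and the same values on $B$;
- $w$ and $w'$ agree in fewer than $\eta\lambda n$ live positions, so $w\ne w'$ by the Claim;
- only $o(n)$ fixed registers have adjacent values in the two leaves.

### Step 5: A close pair of codewords

We assign signals to the live positions, using the arcs of the first leaf. If $j$ lacks $s$, it receives $[s,\nu(\ell_j)]$. For each broken triangle we draw $r$ uniformly and independently, and give $[\rho,r,+]$ to $j_+$ and $[\rho,r,-]$ to $j_-$. Every live position is open, so it receives a nonempty set of signals, that is, a color.

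Consider a complete position in the *ideal situation*. In this situation its own pair $(a,a')$ shows its assigned color, or $\emptyset$ if it is dead. Its moving registers show the colors of their sources, and its fixed registers show $\emptyset$.

Then (A0) and (A1) fail by construction. Condition (A2) fails because the arcs entering $j_+$ and $j_-$ are unique. Condition (A3) can hold at $j_-$ only if its $s$-arc leads to the positive end of a different broken triangle with the same $\rho$ and $r$. The expected number of such coincidences is at most $m^3n/J\le\eta n$. Fix the indices $r$ so that there are at most $\eta n$ of them.

Lemma 4, with these colors, gives a set $E$ with $|E|\le34\varepsilon_kn$ and a set $\mathcal G\subseteq A\times A'$ with

$$|\mathcal G|\ge q^{3|S'|/2-10\varepsilon_kn},\qquad S'=S\setminus E .$$

*Unresolved registers.* In fewer than half of the pairs of $\mathcal G$ are $\eta n$ or more unresolved registers related. Otherwise, a single set $Z$ of at least $\eta n$ such registers would be related on at least $q^{3|S'|/2-11\varepsilon_kn}$ pairs. Apply Lemma 5 to these pairs. By (G1) and (2), both projections of the resulting set have density at least $q^{-\varepsilon_{k+1}n}$ in $V^S$. On one of them, at least $\eta n/2$ unresolved registers are constant or equal to fixed coordinates. This contradicts the definition of a leaf.

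*Mismatched registers.* Call a moving register of a complete position *mismatched* if its sources $j,j'$ in the two leaves are distinct elements of $S'$. Neither leaf has a crowded live position. So any $\eta n$ mismatched registers include $\eta n/(4\Delta)$ whose sources are all distinct.

If such a register is related, then $a_j$ is related to $a'_{j'}$. Given the edge at $j$, this leaves at most $\tau^2q$ choices for the edge at $j'$. Hence at most

$$q^{3|S'|/2-\eta n/(8\Delta)+o(n)}<|\mathcal G|/2$$

pairs have $\eta n$ or more related mismatched registers.

Choose a pair of $\mathcal G$ that avoids both exceptions. It defines two distinct codewords. Set aside the following positions:

- those in $E$;
- those with a related unresolved register or a related mismatched register, at most $2\eta n$;
- the complete positions with a source in $E$ in either leaf, at most $2\Delta|E|$;
- those with an adjacent fixed register, at most $o(n)$.

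At every other position, (A0) fails. Such a position either has a register that shows $\bot$, and so raises no alarm, or is complete and in the ideal situation. The total number of alarms is therefore at most $3\eta n+(2\Delta+1)|E|+o(n)$.

The first term of (3) sums to at most $\lambda^{-1}\eta\lambda n=\eta n$, and the second to at most $|E|$. By (2), the distance between the two codewords is at most

$$4\eta n+(2\Delta+2)|E|+o(n)\le5\eta n .$$

This contradiction completes the proof of Theorem 2. $\square$

## Appendix A

*Proof of Lemma 1.* Let $\mathcal S$ be a ball around the identity $e$ of $F$ that contains $K$ and the generators, and let $m=|\mathcal S|$. Use $m+1$ names. A label is a tuple $(\nu_s)_{s\in\mathcal S}$ of names with $\{s\in K:\nu_s=\nu_e\}\in\mathcal P$. Its own name is $\nu_e$. Its triples are all $(u,s,t)$ with $u=st$ in $F$, together with $(s,e,e)$ for every $s$ with $\nu_s=\nu_e$.

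Suppose that every point of an $F$-set passes. Choose names greedily, so that $i$ and $si$ have different names whenever $s\in\mathcal S$ and $si\ne i$. Label $i$ by the names of the points $si$. Then every point is satisfied.

Conversely, take a model with a fraction $\xi$ of unsatisfied points, and let the generators of $F$ act by their permutations. For all but a fraction $(m+1)\xi$ of the points $i$, both $i$ and all $\sigma_s(i)$ are satisfied.

At a satisfied point, the triple $(e,e,e)$ shows that $\sigma_e$ fixes the point, and $(e,s,s^{-1})$ shows that $\sigma_{s^{-1}}$ agrees with $\sigma_s^{-1}$ there. Induction on word length gives $\sigma_s(i)=si$ for all $s\in\mathcal S$. If $\nu_s=\nu_e$ in the label of $i$, the triple $(s,e,e)$ gives $si=i$. If $si=i$, the condition on names gives $\nu_s=\nu_e$. So $i$ passes, and we may take $\gamma=\min\{\gamma_0,1\}/(m+1)$. $\square$

## Appendix B

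*Proof of Lemma 2.* Independently for each unordered pair of vertices, assign each color with probability $q^{-1/2}$, and no edge with the remaining probability. Property (G1) follows from Chernoff's bound. In (G2), the failure probability for given sets is $\exp\{-\Omega(|U||U'|/\sqrt q)\}$, which beats the number $q^{|U|+|U'|}$ of choices.

For (G3), fix $\pi,\pi'$. For all but $2q$ of the pairs of distinct vertices $(v,v')$ with $\pi(v)\ne v$, the sets $\{v,v'\}$ and $\{\pi(v),\pi'(v')\}$ are distinct two-element sets. Both are edges with probability $O(1/q)$. Each two-element set takes part in at most four of these events, so the events split into seven classes of independent events. In each class, more than $4q\log q$ events occur with probability at most $2^{-4q\log q}$. A union bound over the at most $2^{2q\log q}$ choices of $\pi,\pi'$ completes the proof. $\square$

*Proof of Lemma 3.* As long as some nonconstant coordinate takes a value with probability at least $\tau^{-2}$, condition on that value. The final event has probability at least $\tau^{-2mn}$. Constant coordinates are never adjacent. For any other coordinate, with law $\mu$, let $N(v)$ denote the neighborhood of $v$. By Cauchy–Schwarz and (G1),

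$$\Pr\{\text{adjacent}\}^2\le\sum_{v,v'}\mu(v)\mu(v')\,\mu(N(v)\cap N(v'))\le\tau^{-2}+\tau^{-1}.\qquad\square$$

*Proof of Lemma 4.* Put $k_j(v,v')=\sqrt q\,\mathcal I\{(v,v')\text{ has color }c_j\}+q^{-1/4}$. All expectations below are under uniform laws. For sets $U,U'\subseteq V$ of densities $\mu,\mu'$,

$$\mathbb E[\mathbf 1_U\,k_j\,\mathbf 1_{U'}]\ge\tfrac12\mu^2\mu'^2 .$$

This follows from (G2) if both densities are at least $q^{-1/4}$, and from the constant term otherwise.

For a function $f\ge0$ on $V$, let $f_i$ be its $i$-th largest value and $M_f=\max_if_i(i/q)^2$. Then $\mathbb E\sqrt f\le\sqrt{M_f}(1+\ln q)$. Applying the previous inequality to the maximizing level sets gives

$$\mathbb E[f\,k_j\,f']\ge\frac{M_fM_{f'}}2\ge\frac{(\mathbb E\sqrt f)^2(\mathbb E\sqrt{f'})^2}{2(1+\ln q)^4}.$$

Now induct on $|S|$, taking $f$ and $f'$ to be the squared densities of the slices of $A$ and $A'$. We obtain

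$$\mathbb E\Big[\mathbf 1_A(a)\mathbf 1_{A'}(a')\prod_jk_j(a_j,a_j')\Big]\ge q^{-4\varepsilon n-o(n)}.$$

Expand the product. For some $E$, the number of pairs in $A\times A'$ that have the prescribed colors outside $E$ is at least

$$q^{3|S\setminus E|/2+2|E|+|E|/4-4\varepsilon n-o(n)} .$$

By (G1), this number is at most $q^{3|S\setminus E|/2+2|E|+o(n)}$. So $|E|\le17\varepsilon n$. Fix the most frequent value of $(a_E,a_E')$. $\square$

Appendix C needs the following extension of (G3).

**Lemma 6.** *Let $0<\kappa\le1/10$, let $q$ be large, and let $\pi,\pi':V\to V$ be arbitrary maps. At most $q^{3/2-\kappa/20}$ ordered edges $(v,v')$ have all of the following properties: $\pi(v)\ne v$; $\pi(v)$ is related to $\pi'(v')$; and the fibers of $\pi$ through $v$ and of $\pi'$ through $v'$ have size at most $q^{1-\kappa}$.*

*Proof.* Put $\alpha=\kappa/20$, and suppose that there are more than $q^{3/2-\alpha}$ such edges. We suppress factors polylogarithmic in $q$. We may assume that the two fiber sizes are within a factor two of fixed numbers $f$ and $f'$.

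If $f,f'\le q^{1/5}$, split both maps into injective pieces. Then (G3) bounds the number of edges by $ff'q\le q^{7/5}$, a contradiction.

Otherwise, assume that $f'\ge f$ and $f'>q^{1/5}$. The rest of the argument does not use $\pi(v)\ne v$, so the opposite case is symmetric. There are at most $q/f'$ fibers of $\pi'$, and each meets at most $f'\sqrt q$ edges. So at least $q^{1-\alpha}/f'$ fibers meet at least $f'q^{1/2-\alpha}$ of our edges each. By Cauchy–Schwarz and the bound on common neighbors, the edges meeting such a fiber have at least

$$n_*=\min\{f'q^{1/2-\alpha},\,q^{1-2\alpha}\}$$

distinct left endpoints. Since $n_*\gg f$, at least half of the pairs of these endpoints have distinct images under $\pi$. By (G1), each such pair arises from at most $\tau$ fibers. Hence $(q^{1-\alpha}/f')\,n_*^2\le q^2$. This gives $f'\le q^{3\alpha}$ or $f'\ge q^{1-5\alpha}$, and both are impossible. $\square$

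## Appendix C

*Proof of Lemma 5.* Logarithms are now to base $q$. Constants in $O(\cdot)$ depend only on $m$, and $\lesssim$ denotes inequality up to an additive $O(\varepsilon n)$. Let $(X,X')$ be uniform on $\mathcal G$, and put $Y_h=y_h(X)$ and $Y_h'=y_h'(X')$.

### C.1 Information densities

Let $\iota(U|W)$ be minus the logarithm of the conditional probability of the realized value of $U$, given that of $W$. It is nonnegative and obeys the chain rule. For any probability kernel $Q$ and any constant $C_0$,

$$\Pr\{\iota(U|W)>-\log Q(U|W)+C_0n\log 2\}\le2^{-C_0n}. \tag{C.1}$$

We use (C.1) for only $2^{O(n)}$ choices of $U,W,Q$, indexed by subsets of $S$ and $Z$. Take $C_0$ large in terms of $m$, and call an outcome *typical* if none of the exceptional events occurs. At a typical outcome, up to $\lesssim$, conditioning decreases $\iota$, and $\iota$ is at most the logarithm of the number of possible values.

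We have $\iota(X,X')\ge3|S|/2-\varepsilon n$. By (G1), a symbol costs at most $1/2+o(1)$ once its partner is known. The chain rule then gives, for all $T\subseteq S$ and up to $O(\varepsilon n)$,

$$\iota(X_T)=|T|,\qquad \iota(X|X_T,X')=|T^c|/2 . \tag{C.2}$$

For every subtuple $U$ of $Y$, submodularity and (C.2) give

$$\iota(U|X_{T_1\cap T_2})\lesssim\iota(U|X_{T_1})+\iota(U|X_{T_2}). \tag{C.3}$$

All statements also hold with the two sides interchanged.

### C.2 A dichotomy for every set of coordinates

Fix $T\subseteq S$ and $Z_0\subseteq Z$. Let $\tilde X$ be a conditionally independent copy of $X$ given $(X_T,X',Y_{Z_0})$, and put $\tilde Y_h=y_h(\tilde X)$. We include these copies in the definition of typicality. Let

$$e=\iota(Y_{Z_0}|X_T,X'),\qquad I=\{j\notin T:X_j=\tilde X_j\}.$$

Applying (C.2) to $(\tilde X,X')$ gives $\iota(X,\tilde X,X')\gtrsim3|S|/2+|T^c|/2-e$. Hence

$$\iota(\tilde X|X)+\iota(X'|X,\tilde X)\gtrsim|T^c|+|T|/2-e .$$

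The first term is $\lesssim|T^c|-|I|$. By (G1), the second is $\lesssim(|T|+|I|)/2$. Therefore

$$|I|\lesssim2e,\qquad \iota(\tilde X|X)\gtrsim|T^c|-2e,\qquad \iota(X'|X,\tilde X)\gtrsim|T|/2-e. \tag{C.4}$$

Let $Z_1=\{h:Y_h=\tilde Y_h\}$, which contains $Z_0$. Use (C.1) with the conditional law of $\tilde X$ given $(\tilde X_T,\tilde Y_{Z_1})$, whose values can be read from $X$. This yields $\iota(\tilde X|X)\lesssim|T^c|-\iota(\tilde Y_{Z_1}|\tilde X_T)$. By (C.4) and the symmetry between $X$ and $\tilde X$, we get $\iota(Y_{Z_1}|X_T)\lesssim2e$. In particular,

$$\iota(Y_{Z_0}|X_T)\lesssim2\,\iota(Y_{Z_0}|X_T,X'). \tag{C.5}$$

Now take $Z_0=\emptyset$, so that $e=0$, and let $Z_2=Z\setminus Z_1$. For $h\in Z_2$, the symbol $Y'_h$ is related to the two distinct symbols $Y_h$ and $\tilde Y_h$. By (G1) and (C.4), the pair $(X,\tilde X)$ leaves only $q^{O(\varepsilon n)}$ possibilities for $(X'_{T^c},Y'_{Z_2})$. Hence

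$$|T|/2\lesssim\iota(X'|X,\tilde X)\lesssim\iota(X'|X_T,X'_{T^c},Y'_{Z_2})\lesssim|T|/2-\iota(Y'_{Z_2}|X_T,X'_{T^c}).$$

The last information density is thus $\lesssim0$. Apply the mirror image of (C.5). We conclude that, at a typical pair, every $T$ admits a partition $Z=Z_1(T)\cup Z_2(T)$ with

$$\iota(Y_{Z_1(T)}|X_T)\lesssim0,\qquad \iota(Y'_{Z_2(T)}|X'_{T^c})\lesssim0 . \tag{C.6}$$

### C.3 Finding one coordinate for each function

Put $\kappa=\varepsilon^{1/4}$. Let $K\subseteq Z$, a function of $X$, maximize $\kappa|K|-\iota(Y_K)$. Define $K'$ from $X'$ in the same way, and put $Z^*=Z\setminus(K\cup K')$. Then $\iota(Y_K)\le\kappa mn$. By maximality, at a typical pair,

$$\iota(Y_{Z_0})\gtrsim\kappa|Z_0|\qquad\text{for all }Z_0\subseteq Z^*, \tag{C.7}$$

and likewise for $Y'$.

Fix a typical pair, and define $f_h(T)=\mathcal I\{h\in Z_1(T)\}$. Suppose that $T_1\cap T_2\cap T_3=\emptyset$. By (C.3), (C.6) and (C.7), only $O(\varepsilon n/\kappa)$ indices $h\in Z^*$ have $f_h=1$ on all three sets. Similarly, if $T_1\cup T_2\cup T_3=S$, only $O(\varepsilon n/\kappa)$ have $f_h=0$ on all three.

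We use the robust Arrow theorem [19], [20] in the following form. Place each element of $S$, independently, in a uniformly chosen nonempty proper subfamily of $\{T_1,T_2,T_3\}$. If a Boolean function takes the same value on all three sets with probability $\xi$, then it differs from some $\mathcal I\{j\in T\}$ or $\mathcal I\{j\notin T\}$ on a fraction $O(\xi)$ of all sets $T$.

To exclude the second form, place each element in a uniformly chosen subfamily of even size. The three sets are again uniform and have empty intersection, whereas $\mathcal I\{j\notin T\}$ equals one on all three with probability $1/4$.

Summing over $h$, we obtain a map $\sigma:Z^*\to S$ such that, for uniform $T$, the expected number of $h$ with $f_h(T)\ne\mathcal I\{\sigma(h)\in T\}$ is $O(\varepsilon n/\kappa)$. By (C.6),

$$\mathbb E_T\,\iota(Y_{\sigma^{-1}T}|X_T)\le\zeta n,\qquad \mathbb E_T\,\iota(Y'_{\sigma^{-1}T}|X'_T)\le\zeta n, \tag{C.8}$$

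with $\zeta=O(\varepsilon/\kappa)$. The first inequality involves only $X$ and $\sigma$, and the second only $X'$ and $\sigma$.

### C.4 One map for many pairs

The map $\sigma$ may depend on the pair, but it is nearly determined by either word. Indeed, suppose that $\sigma_1$ and $\sigma_2$ satisfy the same inequality of (C.8) at the same word. Apply (C.3), with $T$ and $T^c$, and then (C.7), to the set $\{h:\sigma_1(h)\in T,\ \sigma_2(h)\notin T\}$. Averaging over $T$ shows that the two maps differ at only $O(\zeta n/\kappa)$ indices.

Keep the typical pairs that have the most frequent value of $(K,K')$. Then delete the left words whose degree is less than $q^{|S|/2-O(\varepsilon n)}$, with a constant large enough that at least half of these pairs remain. The remaining set $\mathcal G_1$ has probability $2^{-O(n)}$, with an exponent independent of $C_0$.

Take the copy $\tilde X$ with $T=Z_0=\emptyset$. By Cauchy–Schwarz, both $(X,X')$ and $(\tilde X,X')$ lie in $\mathcal G_1$ with probability $2^{-O(n)}$. At a typical outcome, $\iota(X|\tilde X)\gtrsim|S|$ by (C.4). Hence some word $\tilde a$ shares a $\mathcal G_1$-neighbor with at least $q^{|S|-O(\varepsilon n)}$ left words. Let $\mathcal G_2$ consist of all pairs of $\mathcal G_1$ that contain one of these left words. Then

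$$|\mathcal G_2|\ge q^{3|S|/2-O(\varepsilon n)} .$$

Fix the map $\sigma$ of one pair of $\mathcal G_1$ that contains $\tilde a$. Every pair of $\mathcal G_2$ ends a walk of three pairs starting at $\tilde a$. So its own map differs from $\sigma$ at only $O(\zeta n/\kappa)$ indices. Thus this single $\sigma$ satisfies (C.8) throughout $\mathcal G_2$, with $\zeta$ replaced by $O(\varepsilon^{1/2})$.

### C.5 Exact dependence on one coordinate

From now on, let $(X,X')$ be uniform on $\mathcal G_2$, and let $H$ denote Shannon entropy. By Gibbs' inequality, (C.8) with $\zeta=O(\varepsilon^{1/2})$ holds with $H$ in place of $\iota$.

Write $Y_{(j)}=Y_{\sigma^{-1}(j)}$ and $\Theta_U=(X_j,Y_{(j)})_{j\in U}$. Let $\psi(p)=\mathbb E\,H(\Theta_U)$, where $U$ contains each $j$ independently with probability $p$. By submodularity, $\psi$ is concave. Moreover, $\psi(0)=0$, $\psi(1)\ge H(X)\gtrsim|S|$, and $\psi(1/2)\le|S|/2+O(\varepsilon^{1/2}n)$. Consequently, for $p=\varepsilon^{1/4}$,

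$$\psi(p)\le p|S|+O(\varepsilon^{1/2}n).$$

It follows that

$$\mathbb E\sum_{j\notin U}H(X_j,Y_{(j)}|\Theta_U)=(1-p)\psi'(p)\le(1-p)\frac{\psi(p)}p\le(1-p)|S|+O(\varepsilon^{1/4}n),$$

$$\mathbb E\sum_{j\notin U}H(X_j|\Theta_U)\ge H(X)-\psi(p)\ge(1-p)|S|-O(\varepsilon^{1/2}n).$$

Subtract these inequalities, and repeat the argument on the primed side. For some $U$, we get

$$H(\Theta_U,\Theta'_U)+\sum_jH(Y_{(j)}|X_j,\Theta_U)+\sum_jH(Y'_{(j)}|X'_j,\Theta'_U)=O(\varepsilon^{1/4}n). \tag{C.9}$$

Draw $(\theta,\theta')$ from the law of $(\Theta_U,\Theta_U')$. Independently for each $j$ and $v$, draw a value from the law of $Y_{(j)}$ given $X_j=v$ and $\Theta_U=\theta$. Do the same on the primed side. These values define maps $\pi_h,\pi_h':V\to V$.

By Jensen's inequality and (C.9), the expected probability of the event

$$Y_h=\pi_h(X_{\sigma(h)}),\qquad Y'_h=\pi'_h(X'_{\sigma(h)})\qquad\text{for all }h\in Z^*$$

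is at least $q^{-O(\varepsilon^{1/4}n)}$. Fix maps that attain this bound, and restrict to the event.

### C.6 Conclusion

Put $\kappa_1=\varepsilon^{1/8}$. For each $h\in Z^*$, the edge $(v,v')$ at coordinate $\sigma(h)$ is of one of four types:

1. $\pi_h(v)=v$;
2. the fiber of $\pi_h$ through $v$ has more than $q^{1-\kappa_1}$ elements;
3. the fiber of $\pi'_h$ through $v'$ has more than $q^{1-\kappa_1}$ elements;
4. none of the above.

Fix the most frequent assignment of types. At least $q^{3|S|/2-O(\varepsilon^{1/4}n)}$ pairs remain. By Lemma 6, only $O(\varepsilon^{1/8}n)$ coordinates can carry an index of type 4. Fix the most frequent values of these coordinates, which makes the corresponding $Y_h$ constant.

For type 2, $Y_h$ has at most $q^{\kappa_1}$ possible values, and for type 3 the same is true of $Y_h'$. Also, each of $Y_K$ and $Y'_{K'}$ has at most $q^{\kappa mn}$ possible values. Fix the most frequent values of all these.

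At least $q^{3|S|/2-O(\varepsilon^{1/8}n)}$ pairs remain. On them, every index of type 1 has $Y_h=X_{\sigma(h)}$, and every other index has $Y_h$ or $Y_h'$ constant. For small $\varepsilon$, the loss $O(\varepsilon^{1/8})$ is at most $\varepsilon^{1/10}$. $\square$
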